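\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewenvironment{proof}{\par\noindent{\bf Proof:} }{\hfill QED.\par\bigskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Lip}{\operatorname{Lip}}

\title[Shnirelman's inequality on Hamiltonian groups]{Green's formula and Shnirelman's inequality on groups of Hamiltonian diffeomorphisms}
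\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58D05; Secondary 53D05, 53D50, 58B20}

\begin{document}

\begin{abstract}
Let $\Ham(M)$ denote the group of Hamiltonian diffeomorphisms of a closed connected symplectic manifold $(M,\omega)$, endowed with the right-invariant $L^2$ metric. Shnirelman's inequality, known for volume-preserving maps of a cube of dimension at least three, bounds the geodesic distance by a power of the $L^2$ distance between maps. We prove that it holds on $\Ham(M)$ if and only if $M$ is simply connected and $[\omega]$ is not a multiple of an integral class, and that the best exponent is then $1/2$. On the other simply connected manifolds of dimension at least four we show that it is restored by measuring displacements in the prequantum bundle.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

Since the work of Arnold \cite{arnold}, motions of an ideal fluid have been regarded as geodesics of the right-invariant $L^2$ metric on the group of volume-preserving diffeomorphisms. Groups of symplectic diffeomorphisms play a similar role in plasma physics, cf. \cite{mw}, \cite{er}. In both settings there are two ways to compare a configuration $\phi$ with the identity. One is the \textit{geodesic distance} $\|\phi\|$, the least length of an admissible motion which produces $\phi$. The other is the mean square displacement of the particles. The second is easy to compute and never exceeds the first.

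Shnirelman \cite{sh1}, \cite{sh2} discovered a converse. For volume-preserving maps of a cube of dimension at least three there exist $C,\alpha>0$ such that
\begin{equation}\label{eq:shn}
\|\phi\|\leq C\Bigl(\int\dist(x,\phi(x))^2\,d\mu\Bigr)^{\alpha/2}.
\end{equation}
No derivative of $\phi$ appears on the right hand side. Schiffer and Zizza \cite{sz} have since reached the optimal exponent $\alpha=1$.

The symplectic case was taken up by Eliashberg and Ratiu \cite{er}. They showed that the geodesic distance is unbounded on compact exact symplectic manifolds, which excludes any such inequality there. Brandenbursky and Shelukhin \cite{bs} proved unboundedness for the two-sphere. The first argument needs a primitive of the symplectic form and the second needs braids. Neither applies to a closed simply connected manifold of higher dimension, and to our knowledge it has remained open whether Inequality \ref{eq:shn} holds on the Hamiltonian group of any closed symplectic manifold.

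The purpose of this paper is to decide the question for all of them. Our main result, Theorem \ref{th:main}, states that \textit{Inequality \ref{eq:shn} holds on $\Ham(M)$ for some $\alpha>0$ if and only if $M$ is simply connected and $[\omega]$ is not a real multiple of an integral class. In that case it holds with $\alpha=1/2$ and with no larger exponent.} For example, on a product of two spheres it holds exactly when the ratio of their areas is irrational. Theorem \ref{th:horizontal} gives a version valid on every simply connected $M$ of dimension at least four. For integral classes it shows that the action of $\phi$ on the fibres of the prequantum bundle is the only information missing from the right hand side.

Parts of our argument are related to the calculus of Gangbo, Kim and Pacini \cite{gkp}. They let diffeomorphisms act on measures, including discrete ones, lift differential forms to the orbits by integration, and control integrals along loops by contracting the loops and applying Green's formula. We use Green's formula in three ways. For Dirac measures it attaches to the motion of each particle an action, defined modulo the periods of $\omega$. For the volume measure and a suitable linear 1-form, in their sense, it forces $\alpha\leq1/2$. For discrete measures, combined with contraction by dilations, it tells us when finitely many particles which return to their places could have been left at rest. The versions of Green's formula which we need are elementary and are proved below.

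Several ideas are borrowed. Replacing maps by permutations of small cubes is Shnirelman's method, and approximating such permutations by Hamiltonian maps goes back to Katok \cite{katok}. Lower bounds through symplectic action are in the spirit of \cite{er}. Our labels are a pointwise form of Polterovich's action--Maslov invariant \cite{polterovich}. Commutators of maps with nearly disjoint supports are a standard tool, cf. \textit{e.g.} \cite{bip}, and sets of zero capacity are used to shorten paths of diffeomorphisms in \cite{jm}. The difficulty is that an approximation in measure leaves an error near the faces of the cubes, and nothing \textit{a priori} bounds the cost of removing it. Theorem \ref{th:central} overcomes this: in the limit, such errors commute with everything.

The paper is organized as follows. Section \ref{s:green} introduces the horizontal displacement and proves the negative results. Section \ref{s:words} enlarges the group so as to include certain discontinuous maps. Section \ref{s:cubes} shows that these include transpositions of cubes, and estimates their cost. Section \ref{s:proof} proves the inequality. Appendix \ref{s:appendix} states the results which we quote.

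\section{Green's formula and the horizontal displacement}\label{s:green}

The goal of this section is to identify the obstructions to Inequality \ref{eq:shn}. Throughout the paper $(M,\omega)$ is closed and connected, of dimension $2n$. We set $\mu:=\omega^n/n!$ and $|U|:=\mu(U)$, and we fix a compatible Riemannian metric. The letters $c,C$, when used in estimates, denote positive constants depending only on these data and on choices made once and for all.

\subsection{The $L^2$ metric}

A \textit{Hamiltonian} is a smooth function $H_t(x)$ on $[0,1]\times M$. It is \textit{normalized} if $\iint H\,d\mu\,dt=0$. We define $X_H$ by $\omega(X_H,\cdot)=dH$, denote its flow by $\phi^t_H$, and set $\phi_H:=\phi_H^1$ and
\[
\ell(H):=\int_0^1\|dH_t\|_{L^2(\mu)}\,dt,\qquad h_H(x):=\int_0^1H_t(\phi_H^t(x))\,dt.
\]
We write $HK$ for the concatenation in which $K$ acts first, and $H^{-1}$ for the reversed motion. If $\ell_H(x)$ is the length of the trajectory of $x$, Minkowski's inequality gives
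\begin{equation}\label{eq:mink}
\|\ell_H\|_{L^2(\mu)}\leq\ell(H).
\end{equation}

Let $G$ be the universal cover of $\Ham(M)$. For $g\in G$, let $\|g\|$ be the infimum of $\ell(H)$ over all $H$ representing $g$. For $\phi\in\Ham(M)$, $\|\phi\|$ is the infimum over its lifts. Then
\begin{equation}\label{eq:norm}
\|gg'\|\leq\|g\|+\|g'\|,\qquad\|g^{-1}\|=\|g\|,\qquad\|gg'g^{-1}\|\leq\Lip(g)\|g'\|,
\end{equation}
so the pseudo-distance $\|g'g^{-1}\|$ makes $G$ a topological group. For $U$ open, $G(U)$ denotes the subgroup represented by Hamiltonians with compact support in $U$. Subgroups corresponding to disjoint sets commute.

Let $\Gamma\subset\R$ be the group of integrals of $\omega$ over spheres. If $M$ is simply connected then $\Gamma\neq0$, by the Hurewicz theorem. In this case $\Gamma$ is dense if $[\omega]$ is not a real multiple of an integral class, and cyclic otherwise.

\subsection{Green's formula}

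For $S:[0,1]^2\to M$ set
\[
\area(S):=\iint\omega(\partial_sS,\partial_tS)\,ds\,dt.
\]
In the language of \cite{gkp}, this is the symplectic area of the surface of Dirac measures $\delta_{S(s,t)}$.

\begin{lemma}\label{l:green}
Let $H$ be a Hamiltonian.

(i) If $\beta$ is a path from $x$ to $y$ and $S(s,t):=\phi_H^t(\beta(s))$, then $h_H(y)=h_H(x)-\area(S)$.

(ii) Let $K_{s,t}$ be a smooth family of functions with $K_{s,0}=K_{s,1}=0$. Define $\phi_{s,t}$ and $H^s$ by $\phi_{0,t}=\phi^t_H$, $H^0=H$ and
\[
\partial_s\phi_{s,t}=X_{K_{s,t}}\circ\phi_{s,t},\qquad\partial_s(H^s_t\circ\phi_{s,t})=(\partial_tK_{s,t})\circ\phi_{s,t}.
\]
Then $H^s$ generates $t\mapsto\phi_{s,t}$. Neither its class in $G$ nor $\iint H^s\,d\mu\,dt$ depends on $s$. Furthermore $h_{H^1}(x)=h_H(x)-\area(S)$, where $S(s,t):=\phi_{s,t}(x)$.
\end{lemma}
\begin{proof}
For (i), integrate $\partial_s(H_t(S))=\omega(\partial_tS,\partial_sS)$.

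In (ii), the velocity $V$ of $t\mapsto\phi_{s,t}$ solves $\partial_sV+[X_K,V]=\partial_tX_K$. So does $X_{H^s}$, because $\partial_sH^s+dH^s(X_K)=\partial_tK$. They coincide for $s=0$, hence for all $s$. Since $K_{s,0}=K_{s,1}=0$, the endpoints of the isotopy and the integral of $H^s$ are constant, and
\[
\partial_sh_{H^s}(x)=\int_0^1(\partial_tK)(S)\,dt=-\int_0^1dK(\partial_tS)\,dt=-\int_0^1\omega(\partial_sS,\partial_tS)\,dt.
\]
\end{proof}

\begin{definition}\label{d:D}
Assume $M$ is simply connected. The \textit{defect} of a path $\gamma$ from $x$ to $\phi_H(x)$ is the class of $h_H(x)-\area(S)$ in $\R/\Gamma$, where $S$ is any homotopy with fixed ends from the trajectory of $x$ to $\gamma$. The \textit{horizontal displacement} $D_H(x)$ is the infimum of the lengths of paths with zero defect.
\end{definition}

\begin{remark}
When $\Gamma$ is cyclic, $H$ determines an automorphism of the prequantum bundle with fibre $\R/\Gamma$. Then $D_H(x)$ is the Carnot--Carath\'eodory distance from a point above $x$ to its image. We will not use this description.
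\end{remark}

\begin{lemma}\label{l:D}
Assume $M$ is simply connected.

(i) $D_H$ is $(1+\Lip\phi_H)$-Lipschitz, $D_{H^{-1}}\circ\phi_H=D_H$, and
\[
D_{HK}\leq D_K+D_H\circ\phi_K,\qquad D_{KHK^{-1}}\circ\phi_K\leq\Lip(\phi_K)\,D_H.
\]

(ii) If $\gamma$ has length $l$ and defect $a$ then
\[
D_H(x)\leq l+C\dist(a,\Gamma)^{1/2},\qquad\dist(a,\Gamma)\leq C(l+D_H(x))^2.
\]
In particular $D_H\leq C$, and $D_H(x)=\dist(x,\phi_H(x))$ if $\Gamma$ is dense.

(iii) For normalized $H$ the function $D_H$ depends only on the class $g\in G$ of $H$. Denoting it by $D_g$, we have $\|D_g\|_{L^2}^2\leq C\|g\|$.
\end{lemma}
\begin{proof}
Defects add under concatenation and change sign under reversal. Let $\beta$ join $x$ to $y$. By Lemma \ref{l:green} (i), the path formed by $\beta$ reversed, $\gamma$ and $\phi_H(\beta)$ has the same defect as $\gamma$. So does $\phi_K(\gamma)$, with respect to $KHK^{-1}$. This proves (i).

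The function $\dist(\cdot,\Gamma)$ is bounded. For bounded $a$, every point lies on a loop of length at most $C|a|^{1/2}$ enclosing area $a$: take a circle in a Darboux chart, repeated if necessary. Conversely a loop of length $l$ encloses an area within $Cl^2$ of $\Gamma$. This proves (ii).

Every smooth homotopy with fixed ends in $\Ham(M)$ arises as in Lemma \ref{l:green} (ii), which gives the first claim of (iii). For the second we may assume that each $H_t$ has mean zero. Applying (ii) to the trajectory and using $D_H\leq C$, we find $D_H^2\leq C(\ell_H+|h_H|)$. We conclude by Inequality \ref{eq:mink} and Poincar\'e's inequality.
\end{proof}

\subsection{The obstructions}

\begin{prop}\label{p:fail}
Assume $M$ is not simply connected, or that it is simply connected and $\Gamma$ is cyclic. Then there exist $\phi_j\in\Ham(M)$ such that $|\{\phi_j\neq Id\}|\to0$ and $\inf_j\|\phi_j\|>0$.
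\end{prop}
\begin{proof}
In the first case choose an embedded non-contractible circle. It has a neighbourhood with symplectic coordinates $q\in\R/\Z$, $p\in\R$, $z\in\R^{2n-2}$. Let $V:=\{p^2+|z|^2<r^2\}$, with $r$ small. Let $V_j$ be smaller tubes of the same form exhausting $V$, and let $\beta_j\in C^\infty_c(V)$ equal $1$ on $V_j$. Set $H_j:=p\,\beta_j$ and $\phi_j:=\phi_{H_j}$. Points of $V_j$ go once around the circle, and points outside $V$ stay at rest.

Any other isotopy ending at $\phi_j$ differs from this one by a loop of diffeomorphisms, whose orbits are all freely homotopic. Thus it moves along non-contractible loops either all points of $V_j$ or all points of $M\setminus V$. Inequality \ref{eq:mink} bounds its length from below.

In the second case let $V$ be a small ball, exhausted by balls $V_j$. Fix $a\notin\Gamma$ and set $H_j:=a\beta_j$. Let $K$ be any normalized Hamiltonian with $\phi_K=\phi_{H_j}$. By Lemma \ref{l:green} (i), all constant paths have the same defect $b$ for the loop $KH_j^{-1}$. For $K$ they thus have defect $a+b$ on $V_j$ and $b$ outside $V$. One of these is at distance at least $\dist(a,\Gamma)/2$ from $\Gamma$. By Lemma \ref{l:D} (ii), $D_K$ is bounded below on one of the two sets, uniformly in $j$ and $K$. We conclude by Lemma \ref{l:D} (iii).
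\end{proof}

\begin{prop}\label{p:sharp}
Assume $M$ is simply connected and $n\geq2$. For every small $\epsilon>0$ there exists a normalized $H$ such that $\|D_H\|_{L^2}\leq C\epsilon$ and $\|\phi_H\|\geq c\sqrt\epsilon$.
\end{prop}
\begin{proof}
Inside a Darboux chart choose an open set $U\times T^n$ with action-angle coordinates $(I,\vartheta)$, so that $\dot\vartheta=\nabla_IH$. Since $n\geq2$ there is a divergence-free field $a\in C_c^\infty(U,\R^n)$ with $a_1\not\equiv0$. Set $\xi:=\sum a_i(I)\,d\vartheta_i$. The associated linear 1-form on measures vanishes at $\mu$ in all Hamiltonian directions:
\begin{equation}\label{eq:linear}
\int_M\xi(X_K)\,d\mu=\int a\cdot\nabla_IK\,dI\,d\vartheta=0.
\end{equation}
Let $B(x,y)$ be the integral of $\xi$ along a measurably chosen minimizing geodesic from $x$ to $y$. If $\gamma$ joins these points and has length $l$, then $|\int_\gamma\xi-B(x,y)|\leq Cl^2$. This follows from Green's formula for small $l$ and is obvious otherwise. Apply it to the trajectories of any Hamiltonian isotopy ending at $\phi$. Equation \ref{eq:linear} and Inequality \ref{eq:mink} yield
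\begin{equation}\label{eq:flux}
\Bigl|\int_MB(x,\phi(x))\,d\mu\Bigr|\leq C\|\phi\|^2.
\end{equation}

Choose smooth sawtooth functions $k_j$ such that $k_j\to0$ uniformly and $k_j'\to1$ in measure on bounded intervals. Let $H_j$ be $\epsilon a_1(I)k_j(I_1)$ minus its mean. Its flow preserves $I$ and translates $\vartheta$ with velocity $\nabla_IH_j$, which converges in measure to $(\epsilon a_1,0,\dots,0)$. Furthermore $h_{H_j}\to0$ uniformly. Since $B$ and $D_{H_j}$ are uniformly bounded, for large $j$ we have $\|D_{H_j}\|_{L^2}\leq C\epsilon$ and
\[
\int_MB(x,\phi_{H_j}(x))\,d\mu=\epsilon\int a_1^2\,d\mu+O(\epsilon^2).
\]
We conclude by Inequality \ref{eq:flux}.
\end{proof}

\section{A calculus of discontinuous motions}\label{s:words}

From now until Theorem \ref{th:horizontal} we assume that $M$ is simply connected and that $n\geq2$. The goal of this section is to show that certain discontinuous limits of Hamiltonian motions are determined, up to a central element, by what they do to almost every particle.

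\subsection{Words and labels}

Let $\W_0$ be the free group on the set of Hamiltonians. We call its elements \textit{smooth words} and read them as concatenations. Thus $w\in\W_0$ has a class in $G$, a time-one map which we also denote by $w$, and functions $h_w$, $D_w$.

Assume $w$ is the identity near $x$, and let $S$ contract the trajectory of $x$ to the constant loop. In a symplectic trivialization of $S^*TM$ the differential of the flow at $x$ defines a class $\nu\in\pi_1(Sp(2n,\R))=\Z$. Changing $S$ changes the pair $(h_w(x)-\area(S),\nu)$ by an arbitrary element of a subgroup $\Lambda\subset\R\times\Z$, the image of $\pi_2(M)$. The projection of $\Lambda$ to $\R$ is $\Gamma$.

\begin{definition}
The \textit{label} of $w$ at $x$ is the class of this pair in $(\R\times\Z)/\Lambda$. We say that $w$ is \textit{trivial at $x$} if it is the identity near $x$ and has label zero. Two words $v,w$ \textit{agree at $x$} if $v^{-1}w$ is trivial at $x$.
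\end{definition}

Labels are additive and invariant under conjugation. By Lemma \ref{l:green} (i) they are locally constant. The constant Hamiltonian $a$, which we denote by $\theta_a$, has label $(a,0)$ everywhere.

Fix $x_0\in M$ and let $P$ be the set of smooth words modulo agreement at $x_0$. It projects onto $M$ by $v\mapsto v(x_0)$, and $\W_0$ acts on it on the left. Two words act in the same way above $x$ if and only if they agree at $x$. Identities between words \textit{over} a subset of $M$ will refer to this action.

\begin{lemma}\label{l:transitive}
Let $x_1\neq x_2$, and let $v_1,v_2$ be smooth words with $v_1(x_1)\neq v_2(x_2)$. Then some smooth word agrees with $v_1$ at $x_1$ and with $v_2$ at $x_2$.
\end{lemma}
\begin{proof}
We may assume $v_1=1$. Choose $u$, supported away from $x_2$ and $v_2(x_2)$, which moves $x_1$ off the trajectory of $x_2$ under $v_2$. Cut off the letters of $v_2$ near $u(x_1)$, leaving them unchanged near that trajectory. If $v$ is the resulting word, $u^{-1}vu$ is as required.
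\end{proof}

\begin{lemma}\label{l:loop}
If a smooth word is trivial at each point of a finite set $X$, then its class belongs to $G(M\setminus X)$.
\end{lemma}
\begin{proof}
Write $X=\{x_1,\dots,x_m\}$. Let $\mathcal F$ be the manifold of $m$-tuples of symplectic frames at distinct points. The isotopy defines a loop in $\mathcal F$. By assumption its $l$-th component has a contraction in the frame bundle whose projection has area $h_w(x_l)$. The diagonals of $M^m$ have codimension $2n>2$. After a perturbation relative to the boundary, which preserves the areas, these contractions thus form a contraction $S(s,t)$ in $\mathcal F$.

Every tangent vector to $\mathcal F$ is induced by a function on $M$, as one sees using polynomials of degree two in Darboux charts. By a partition of unity this function can be chosen to depend linearly on the vector and smoothly on the base point. Let $K_{s,t}$ correspond to $\partial_sS$. Lemma \ref{l:green} (ii) produces a Hamiltonian in the same class, with $h(x_l)=0$, whose flow $\psi_t$ fixes each $x_l$ and has differential $Id$ there.

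In a Darboux chart centred at $x_l$ set $\psi_{s,t}(y):=(1-s)^{-1}\psi_t((1-s)y)$. This family extends smoothly to $s=1$. Near $0$ it is the identity for $s=1$, for $t=0$ and for $t=1$. Its $s$-derivative is generated near $0$ by functions $K_{s,t}$ vanishing at $0$. Cut them off and apply Lemma \ref{l:green} (ii) again. The new flow is the identity near $X$ at all times. Its Hamiltonian thus equals a function $a_l(t)$ near $x_l$, and $\int a_l\,dt=0$.

Finally subtract $\sum a_l(t)\beta_l$, where $\beta_l$ is supported in that neighbourhood and equals $1$ near $x_l$. This changes the isotopy by a contractible loop.
\end{proof}

\subsection{Shears}

Let $E$ be the completion of $G$ described in Appendix \ref{s:appendix}, (A1), and let $Z$ be its centre. We use the same symbol for an element of $G$ and its image in $E$. We denote by $\|\cdot\|_Z$ the quotient norm on $E/Z$. The relations \ref{eq:norm} extend to both groups, with $g\in G$ in the last one.

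\begin{definition}
A \textit{shear} is a pair $\mathsf c=(k,f)$, where $f\in C^\infty(M)$ and $k:\R\to\R$ is continuous and piecewise linear, with slopes in $\{0,1\}$ and finitely many corners, all of them regular values of $f$. We set
\[
\mathsf c[x]:=\{\phi_f^t(x):\ t\text{ is a one-sided derivative of }k\text{ at }f(x)\}.
\]
\end{definition}

Let $k_j$ be the mollification of $k$ by an even non-negative kernel supported in $[-1/j,1/j]$. The flows of the functions $k_j\circ f$ commute and their differentials converge in $L^2$. Their classes therefore converge to an element of $E$, again denoted by $\mathsf c$, and $\|\mathsf c\|\leq\|d(k\circ f)\|_{L^2}$.

Let $\W$ be the free group on all Hamiltonians and shears. We call its elements \textit{words}. Replacing each shear by $k_j\circ f$ turns $w\in\W$ into smooth words $w_j$, its \textit{smoothings}. Their classes converge, which defines a homomorphism $\W\to E$.

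A shear also acts on $P$ above any $x$ such that $f(x)$ is not a corner: we let it act as the Hamiltonian $\bar k\circ f$, where $\bar k$ is the affine function equal to $k$ near $f(x)$. It follows that for each word $w$ there is an open set $R_w$, the complement of finitely many compact hypersurfaces, on which $w$ acts locally as a smooth word. Over any compact subset of $R_w$ it acts as $w_j$, for large $j$.

\begin{definition}
Let $\PP$ be the quotient of $\W$ by the normal subgroup of words which act trivially above almost every point.
\end{definition}

The function $D_w$ is defined almost everywhere for $w\in\PP$, and satisfies the last three relations of Lemma \ref{l:D} (i), with $K$ smooth in the last one.

\subsection{Words which act trivially}

We first show that a small motion can be made to avoid a narrow strip in a hypersurface.

\begin{lemma}\label{l:strip}
Consider Darboux coordinates $(q,p)$ on $[-6r,6r]^{2n}$, and set $B:=(-r,r)^{2n}$. Every $g\in G(B)$ is a limit of elements of
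\[
G\bigl((-5r,5r)^{2n}\setminus\{p_1=0,\ |q_2|\leq r\}\bigr).
\]
\end{lemma}
\begin{proof}
Let $H$, supported in $B$, represent $g$. Fix $\eta>0$ and set $\Delta:=\{p_1=0,\ p_2\in\eta\Z\}$. Points of the plane have zero capacity, so there is a smooth $\chi(p_1,p_2)$ which equals $1$ near $\Delta$ and has arbitrarily small norm in $W^{1,2}(B)$. Set $K_t:=H_t\cdot\chi\circ(\phi_H^t)^{-1}$. Then $\ell(K)\leq C(H)\|\chi\|_{W^{1,2}(B)}$. Furthermore $K$ coincides with $H$ along all trajectories which start near $\Delta$, so $\phi_K^t=\phi_H^t$ there. The isotopy $(\phi_K^t)^{-1}\phi_H^t$ is generated by $(H_t-K_t)\circ\phi_K^t$, which vanishes near $\Delta$. We thus obtain $g'\in G(B\setminus\Delta')$ with $\|g'g^{-1}\|<\eta$, where $\Delta'$ is the closed $\eta'$-neighbourhood of $\Delta$ for some $\eta'>0$.

Let $b$ be a smoothed triangular wave such that $|b|\leq3r\eta$, $|b'|\leq3r$, and $|b'|=3r$ outside the $\eta'$-neighbourhood of $\eta\Z$. Fix $\beta\in C_c^\infty(-1,1)$ with $0\leq\beta\leq\beta(0)=1$. Let $u$ be the class of
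\[
\beta(p_1/\sqrt\eta)\,b(p_2),
\]
multiplied by a fixed cutoff equal to $1$ on $[-5r,5r]^{2n}$. This function has bounded gradient and support of measure $O(\sqrt\eta)$, so $\|u\|=O(\eta^{1/4})$.

On $B$ the map $u$ preserves $p$, changes $q_1$ by $O(\sqrt\eta)$ and changes $q_2$ by at most $3r$. At points of $B\setminus\Delta'$ with $p_1=0$ it changes $q_2$ by exactly $\pm3r$. Hence $ug'u^{-1}$ belongs to the required subgroup for small $\eta$. It tends to $g$ as $\eta\to0$.
\end{proof}

\begin{lemma}\label{l:bridge}
Let $\mathsf c=(k,f)$ be a shear, $x\in M$ and $g\in G(M\setminus\mathsf c[x])$. Then $x$ has a neighbourhood $B$ such that $g$ commutes with $\mathsf c\,G(B)\,\mathsf c^{-1}$ in $E$.
\end{lemma}
\begin{proof}
Let $\mathsf c_j$ be the smoothings. If $f(x)$ is not a corner then, for small $B$ and large $j$, $\mathsf c_j(B)$ misses the support of a Hamiltonian representing $g$, and the claim follows.

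Otherwise set $\Sigma:=\{f=f(x)\}$ and $\gamma:=\{\phi_f^t(x):0\leq t\leq1\}$. This is an embedded arc or circle in $\Sigma$, and $\mathsf c[x]=\{x,\phi_f(x)\}$. Each point of $\gamma\setminus\mathsf c[x]$ is the centre of a chart as in Lemma \ref{l:strip}, disjoint from $\mathsf c[x]$, in which $p_1=f-f(x)$ and $\gamma$ lies on the $q_1$-axis. By fragmentation (A2), $g$ is a finite product of elements supported either in the inner cube of such a chart or away from $\gamma$.

Apply Lemma \ref{l:strip} to the factors of the first kind. We find a compact set $Y$, the union of a neighbourhood of $\mathsf c[x]$ in $M$ and of a neighbourhood of $\gamma$ in $\Sigma$, such that $g$ is a limit of elements $g'\in G(M\setminus Y)$.

Recall that $\mathsf c_j(y)=\phi_f^{t}(y)$ with $t=k_j'(f(y))\in[0,1]$. For $y$ near $x$ we have $t\in\{0,1\}$ unless $|f(y)-f(x)|\leq1/j$. So if $B$ is small, depending only on $Y$, every neighbourhood of $Y$ contains $\mathsf c_j(B)$ for large $j$. Each $g'$ then commutes with $\mathsf c_jG(B)\mathsf c_j^{-1}$ for large $j$. Let first $j\to\infty$, then $g'\to g$.
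\end{proof}

\begin{theorem}\label{th:central}
A word which acts trivially above almost every point defines a central element of $E$. Consequently $\W\to E$ induces a homomorphism $\PP\to E/Z$.
\end{theorem}
\begin{proof}
For $R\subset M$ open, the set $U_{\mathsf c}(R):=\{x:\mathsf c[x]\subset R\}$ is open. Let $\CC(R)$ be the closed subgroup of $E$ generated by the groups $\mathsf c\,G(U_{\mathsf c}(R))\,\mathsf c^{-1}$, for all shears $\mathsf c$. Taking $k=0$ shows that $G(R)\subset\CC(R)$, so $\CC(M)=E$.

Let $w$ be the given word. Since labels are locally constant, it is trivial at every point of $R_w$. Let $U$ be open and relatively compact in $U_{\mathsf c}(R_w)$. For large $j$, $w_j$ is trivial on the compact set $\mathsf c[\overline U]$. By Lemma \ref{l:loop} its class belongs to $G(M\setminus\mathsf c[x])$ for each $x\in U$. By Lemma \ref{l:bridge} and fragmentation it commutes with $\mathsf c\,G(U)\,\mathsf c^{-1}$. In the limit, $w$ commutes with $\CC(R_w)$.

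It is now enough to prove that $\CC(R)\subset\CC(R\setminus\Sigma)$ for every open $R$ and every compact hypersurface $\Sigma$. Indeed, induction then gives $\CC(R_w)=E$.

Fix $x\in R\cap\Sigma$. Choose $f$ such that $df(x)\neq0$, $\Sigma=\{f=0\}$ near $x$, and $\phi_f(x)\neq x$. Composing $f$ with an element of $G(M\setminus\{x\})$ we can arrange that $\phi_f(x)\in R\setminus\Sigma$. Choose a neighbourhood $B\subset R$ of $x$ on which $\Sigma=\{f=0\}$ and such that $\phi_f(B)\subset R\setminus\Sigma$. For regular values $\pm\delta$, let $\mathsf c_\delta$ be the shear defined by $f$ and $k(t)=\max(-\delta,\min(t,\delta))$. Then $B\subset U_{\mathsf c_\delta}(R\setminus\Sigma)$, and
\[
\|\mathsf c_\delta\|^2\leq\int_{\{|f|<\delta\}}|df|^2\,d\mu\to0\quad\text{as }\delta\to0.
\]
Thus $G(B)\subset\CC(R\setminus\Sigma)$. By fragmentation, $G(R)\subset\CC(R\setminus\Sigma)$.

Now let $\mathsf c=(k,f)$ be any shear and $x\in U_{\mathsf c}(R)$. Choose $g\in G(R)$ which moves the finite set $\mathsf c[x]$ off $\Sigma$, and set $\mathsf c':=(k,f\circ g^{-1})$. For a small neighbourhood $B$ of $x$ we have $g(B)\subset U_{\mathsf c'}(R\setminus\Sigma)$. Hence
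\[
\mathsf c\,G(B)\,\mathsf c^{-1}=g^{-1}\,\mathsf c'\,G(g(B))\,\mathsf c'^{-1}g\subset\CC(R\setminus\Sigma).
\]
One more use of fragmentation concludes the proof.
\end{proof}

\section{Transpositions of cubes}\label{s:cubes}

By Theorem \ref{th:central} we may estimate $\|\cdot\|_Z$ using any word with the correct action. The goal of this section is to do this for products of disjoint transpositions.

Set $Q:=(0,1)^{2n}$. Let $\iota_1,\dots,\iota_m$ be smooth words and let $Y$ be an open set with pairwise disjoint images $\iota_l(Y)$. We denote by $(\iota_1,\dots,\iota_m)_Y$ the map of $P$ which acts as $\iota_{l+1}\iota_l^{-1}$ over $\iota_l(Y)$, with indices modulo $m$, and trivially elsewhere.

\subsection{Constructions in $\R^{2n}$}

Words and labels also make sense in $\R^{2n}$, with $\Lambda=0$. Here we use compactly supported Hamiltonians, and shears $(\max(\cdot,0),f)$ where $f$ is a negative constant outside a compact set. Identities between actions of such words remain true in any Darboux chart of $M$ containing a cube which supports them. They are also preserved by the substitution $H(x)\mapsto\lambda^2H((x-z)/\lambda)$, which multiplies actions by $\lambda^2$ and lengths by $\lambda^{n+1}$.

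Let $t_v$ be the Hamiltonian $\omega(v,\cdot)$, cut off far from the region under consideration. It generates translation by $v$. Computing the area of a triangle gives, over that region,
\begin{equation}\label{eq:heis}
t_vt_{v'}=t_{v+v'}\,\theta_{\omega(v,v')/2}.
\end{equation}

\begin{example}[Rigid motions]\label{e:rigid}
Fix a cutoff $\beta$ supported in $B(0,2)$ and equal to $1$ near $\overline{B(0,1)}$. Let $x_l(t)$ be paths which stay at mutual distance at least $4\rho$. The Hamiltonian
\[
\sum_l\beta((x-x_l)/\rho)\,\omega(\dot x_l,x-x_l)
\]
carries the balls $B(x_l,\rho)$ by translations, vanishes at their centres, and has speed at most $C\max|\dot x_l|$. If the paths are closed, its label on the $l$-th ball is $(\frac12\oint\omega(x_l,dx_l),0)$.

Similarly, $\beta(x/\rho)(a\pm\pi\nu(q_1^2+p_1^2))$ has label $(a,\nu)$ on $B(0,\rho)$, for the appropriate sign. Its speed is at most $C(|a|/\rho+|\nu|\rho)$. Finally $\beta(x/\rho)\pi|x|^2/2$ induces $x\mapsto-x$ on this ball.
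\end{example}

\begin{lemma}\label{l:gadget}
If $Q\cap(Q+v)=\emptyset$ then $(1,t_v)_Q$ is, almost everywhere, the action of a word in $\R^{2n}$.
\end{lemma}
\begin{proof}
We use the following fact on permutations. Assume $a$ and $b$ act trivially outside two sets with intersection $Y$, and that $a(Y)$, $b(Y)$ are both disjoint from $Y$. Then $[a,b]:=aba^{-1}b^{-1}$ is the 3-cycle $y\mapsto ay\mapsto by\mapsto y$, for $y$ above $Y$.

For large $r$, consider the two balls of radius $r$ centred at $\pm(r-2)e_1$. Their intersection $Y_0$ contains $Q$ and lies in $B(0,\rho)$, where $\rho:=2\sqrt r$. Call $(\iota_1,\iota_2,\iota_3)$ \textit{admissible} if $\iota_l(x)=\pm x+v_l$ on $B(0,\rho)$, with the $v_l$ at mutual distance at least $4\rho$. By Example \ref{e:rigid}, any admissible triple can be carried to any other, over $B(0,\rho)$, by a smooth word. Call $Y\subset B(0,\rho)$ \textit{good} if $(\iota_1,\iota_2,\iota_3)_Y$ is the action of a word for one admissible triple. By conjugation this is then true for all of them.

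The shear with Hamiltonian $\frac\pi2\max(r^2-|x-z|^2,0)$ reflects $B(z,r)$ in its centre and acts trivially outside. The commutator of these shears for our two balls shows that $Y_0$ is good.

Let $Y$ be good and let $f_0$ be a non-constant affine function. Choose an admissible triple $(1,t_{v'},t_{v''})$ such that $f_0<0$ on $B(v',\rho)\cup B(v'',\rho)$. Let $f$ equal a large positive multiple of $f_0$ on a still larger ball, with $0$ a regular value and $f=-1$ near infinity. The commutator of $(1,t_{v'},t_{v''})_Y$ with the shear $\max(f,0)$ shows that $Y\cap\{f_0>0\}$ is good. After $4n$ steps we find that $Q$ is good.

Now divide $Q$ and $Q+v$ into cubes of side $1/2$, and add two distant cubes of that size. The map $(1,t_v)_Q$ is a product of $4^n$ transpositions of these cubes, so it is an even permutation. The alternating group is generated by the 3-cycles involving both added cubes. After dilating and translating, we have just shown that these are actions of words.
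\end{proof}

\begin{lemma}\label{l:routing}
There exist integers $K,R\geq10$, depending only on $n$, with the following property. Let $x_1,y_1,\dots,x_m,y_m\in\overline Q$ be at mutual distance at least $K\epsilon$, where $K\epsilon\leq1$. Assume $|a_l|\leq a_0$ and $\epsilon|\nu_l|\leq1$. Let $u_l$ be the translation generated by $\omega(y_l-x_l,\cdot-x_l)$, followed by the label $(a_l,\nu_l)$.

Then $\prod_l(1,u_l)_{x_l+\epsilon Q}$ is the action of a word supported in $[-R,R]^{2n}$. For large $j$ its smoothings are homotopic, with fixed ends and with support in that cube, to isotopies of length at most $C(n,a_0)(m\epsilon^{2n})^{1/2}$.
\end{lemma}
\begin{proof}
Set $\delta:=16n\epsilon$ and $K:=160n^2$. Then $\epsilon Q\subset B(0,\delta/8)$ and $\delta\leq1/20$. Call \textit{sites} the points of $\delta\Z^{2n}\cap[0,4]^{2n}$. Call a motion of $2m$ points \textit{tame} if it takes unit time, has speed at most $C(n,a_0)$, stays in $[-3,7]^{2n}$ and keeps mutual distances at least $\delta/2$. By Example \ref{e:rigid}, with $\rho=\delta/8$, tame motions produce words of the required length.

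Moving each $x_l$, $y_l$ to a nearest site is tame. Any two placements of the points on distinct sites are also joined by a tame motion. Indeed, by (A3) they differ by $O(1/\delta)$ rounds of disjoint exchanges of adjacent sites. To perform an exchange, move the occupants antipodally along an ellipse with semi-axes $\delta/2$ and $\delta/4$.

Choose $m$ disjoint pairs of sites $z_l$, $z_l+\delta e_1$. Place at each $z_l$ a copy, dilated by $\epsilon$, of the word of Lemma \ref{l:gadget} for $v=16ne_1$. Let $\tau$ be the product of these copies. Their smoothings have length $O(\epsilon^{n+1})$. They fall into boundedly many families with disjoint supports, and the members of a family can be run simultaneously. Thus $\tau$ satisfies the required bound.

Let $b$ come from a tame motion taking $z_l$ to $x_l$ and $z_l+\delta e_1$ to $y_l$. Then $b\tau b^{-1}$ is the desired product, except that its labels are $(a_l',0)$. The $a_l'$ are areas enclosed by loops of bounded length, so they are bounded. It remains to conjugate by a word which is the identity on the balls of radius $\delta/8$ about our points, with label $0$ at $x_l$ and $(a_l-a_l',\nu_l)$ at $y_l$.

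Round the $2m$ real parts of these labels to at most $1+1/\delta$ values, with errors $O(\delta)$. By the second part of Example \ref{e:rigid}, the errors and the $\nu_l$ are produced with bounded speed. For the rounded values, move the points to sites so that all points in a layer $\{q_2=\mbox{const}\}$ have the same value. This is possible because $2m\leq(2+1/\delta)^{2n}$, so at most $3+2/\delta$ layers are needed. Translate each layer around a loop of bounded length and of diameter at most $2$ in the $(q_1,p_1)$-plane, enclosing the prescribed area. Then undo the first motion. The whole motion is tame and has the required labels.
\end{proof}

\subsection{Matchings in $M$}

Multiplying $\omega$ by a constant does not affect our claims. We may thus identify $[-10R,10R]^{2n}$ with a subset of $M$ through a Darboux chart, and define $t_v$ there for $v\in[-3,3]^{2n}$ using a fixed cutoff. By Lemma \ref{l:transitive} and compactness we can fix smooth words $g_1,\dots,g_J$ such that the sets $g_j(Q)\times g_j(Q)$ cover $M\times M$.

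\begin{definition}
A \textit{cube} is an open subcube of $Q$, parallel to the axes, with rational vertices. A \textit{transposition} is a map $(\iota,\iota')_Y$, where $Y$ is a cube, $\iota(Y)\cap\iota'(Y)=\emptyset$ and $\iota(y)\neq\iota'(y)$ for all $y\in\overline Y$. A \textit{matching} is a finite product $\sigma$ of transpositions with disjoint supports. We denote by $m(\sigma)$ the measure of its support.
\end{definition}

Subdividing the cubes does not change a matching, up to null sets. The next lemma says that matchings are essentially made of translations.

\begin{lemma}\label{l:rectify}
Let $\sigma$ be a matching and $\eta>0$. Let $b_j$ be finitely many smooth words, and let $U_j\subset b_j(Q)$ be disjoint open sets covering almost all of the support of $\sigma$. After subdivision we can write $\sigma=\sigma_1\sigma_2$ with $m(\sigma_2)<\eta$, and find a smooth word $u$ with $\|u\|<\eta$ and $D_u<\eta$, such that $u\sigma_1u^{-1}$ is a product of transpositions
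\[
(b_it_v\theta_a,\ b_jt_{v'}\theta_{a'})_Y
\]
with $v,v',a,a'$ rational. The images of the closed cubes $\overline Y$ are pairwise disjoint, and lie in the corresponding sets $U_i$, $U_j$.
\end{lemma}
\begin{proof}
Call a smooth word \textit{small} if the integral in time of the $C^1$ norm of its Hamiltonian is as small as we wish. Let $O\subset Q$ be open and let $g$ be a smooth word with $g(O)\subset Q$. We claim that there is a small $u$, supported in $O$, such that $gu$ locally agrees with words $t_v\theta_a$, with $v,a$ rational, on an open subset of $O$ of nearly full measure.

We compose $g$ on the right with four corrections. Each is supported in finitely many disjoint tiny balls which nearly fill the open set obtained at the previous step.

First we make $g$ locally affine. Let $A$ be its affine approximation at the centre of a ball of radius $\rho$. Conjugating by dilations joins the identity to $g^{-1}A$, through Hamiltonians which vanish to third order at the centre. Cut them off in a shell of small fixed relative width. Their $C^1$ norms are $O(\rho^2)$, and their time-one map equals $g^{-1}A$ on most of the ball.

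Next we make $g$ locally a translation. Consider the matrices $L\in Sp(2n,\R)$ such that every bounded open set supports small words whose differential equals $L$ on an open subset of nearly full measure. By dilation and Vitali's theorem it suffices to check this on one ball, without smallness. These matrices are closed under inversion and conjugation. They are closed under products, as one sees by choosing the second word inside the subset given by the first. They include the rotations $e^{it}Id$, obtained from radial Hamiltonians. By (A4) they form all of $Sp(2n,\R)$, and we can take $L=(dg)^{-1}$ on each ball.

Now $g$ differs locally from some $t_v$ by a label $(a,\nu)$, and finitely many labels occur on a subset of nearly full measure. We remove $\nu$ by rotations as in Example \ref{e:rigid}, with a sharp cutoff. These are small on tiny balls. Finally we fix finitely many balls and cutoffs, and make $v$ and $a$ rational using affine Hamiltonians with tiny coefficients and Equation \ref{eq:heis}. This proves the claim.

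For each word $\iota$ of the matching, with cube $Y$, apply the claim to $b_j^{-1}\iota$ on $Y\cap\iota^{-1}(U_j)$. Let $u_\iota$ be the product over $j$ of the resulting words, and set $u:=\prod_\iota\iota u_\iota\iota^{-1}$. Then $u\iota=\iota u_\iota$ over $Y$. The bounds on $u$ follow from the relations \ref{eq:norm} and Lemma \ref{l:D}. We define $\sigma_1$ by finitely many cubes with disjoint closures, nearly filling the open sets where both words of a transposition have the required form.
\end{proof}

\begin{prop}\label{p:matching}
Every matching $\sigma$ belongs to $\PP$. If $D_\sigma\leq r$ almost everywhere, with $r>0$, then
\[
\|\sigma\|_Z\leq C\,r\,m(\sigma)^{1/2}.
\]
In particular $\|\sigma\|_Z\leq C\,m(\sigma)^{1/2}$ for every matching.
\end{prop}
\begin{proof}
Assume first that $\sigma=\prod(1,t_v\theta_a)_Y$, where all the closed cubes $\overline Y$, $\overline Y+v$ are disjoint and lie in $\overline Q$. Set $r_1:=\min(Cr,1)$, with $C$ such that $|v|_\infty\leq r_1$. Subdivide into cubes $x+\epsilon Q$. By Lemma \ref{l:D} (ii), applied to the segment from $x$ to $x+v$, each small transposition has the form considered in Lemma \ref{l:routing}, with a label represented by a pair $(a',\nu)$ such that $|a'|\leq Cr_1^2$. Before reduction modulo $\Lambda$ the labels range over a bounded subset of $\R\times\{0\}$, independent of $\epsilon$. Finitely many elements of $\Lambda$ therefore suffice, so $\nu$ stays bounded as $\epsilon\to0$.

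Each $x$ lies in a box of the grid $r_1\Z^{2n}$, and the concentric box of side $3r_1$ contains $x+v$. Sort the transpositions by the position of this box modulo $6R+1$, and by the position of the small cube within $Y$ modulo $K$. There are boundedly many classes. For small $\epsilon$, all corners $x$, $x+v$ in a class are at mutual distance at least $K\epsilon$. Apply Lemma \ref{l:routing}, dilated by $3r_1$, in each box. Within a class the resulting isotopies have disjoint supports. Running them simultaneously at constant speed, the squares of their lengths add. This gives $\|\sigma\|_Z\leq Cr_1m(\sigma)^{1/2}$.

Next let $(\iota,\iota')_Y$ be any transposition. By Lemma \ref{l:transitive} and compactness of $\overline Y$, it has a subdivision into transpositions which are conjugate, by smooth words, to transpositions of the above kind. Hence it belongs to $\PP$. Furthermore, any matching $\sigma'$ formed by some of the cubes of a finer grid satisfies
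\begin{equation}\label{eq:rough}
\|\sigma'\|_Z\leq C(\iota,\iota',Y)\,m(\sigma')^{1/2}.
\end{equation}
To see this, split those cubes into $4^n$ families with disjoint closures, conjugate, and use the first case with $D\leq C$.

Now consider the general case. After subdividing, splitting into $J$ classes and conjugating by the words $g_j^{-1}$, we may assume that $\sigma$ is supported in $Q$. This only affects the constants. Apply Lemma \ref{l:rectify} with $b_1=1$ and $U_1=Q$. By Equation \ref{eq:heis}, $u\sigma_1u^{-1}$ falls under the first case, with $D\leq r+2\eta$. By Inequality \ref{eq:rough},
\[
\|\sigma\|_Z\leq2\eta+C(r+2\eta)\,m(\sigma)^{1/2}+C(\sigma)\,\eta^{1/2}.
\]
We conclude by letting $\eta\to0$.
\end{proof}

\section{Shnirelman's inequality}\label{s:proof}

We now show that permutations of cubes are dense in $E/Z$, lift them to $E$, and estimate the lifts.

\subsection{Permutations of cells}

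Set $U_j:=g_j(Q)\setminus\bigcup_{i<j}g_i(\overline Q)$. These sets are open and disjoint, and cover almost all of $M$. In this section $N$ runs through large factorials.

A \textit{cell} of level $N$ is a set $g_j(v+Q/N)$, with $v\in\Z^{2n}/N$, whose closure lies in $U_j$. Its \textit{markings} are the words $g_jt_v\theta_{k/2N^2}$, $k\in\Z$. Given markings $\iota,\iota'$ of two distinct cells, the corresponding \textit{reflection} exchanges $\iota$ and $\iota'$, commutes with the shift of $k$, and fixes the markings of all other cells. The reflections generate a group $A_N$ of permutations of the set of markings. It is the affine symmetric group, cf. (A5).

The group $A_N$ acts on $P$: over a cell with marking $\iota$, $w$ acts as $(w\iota)\iota^{-1}$. A reflection acts as $(\iota,\iota')_{Q/N}$, so the image $F_N$ of $A_N$ lies in $\PP$. By Equation \ref{eq:heis}, the groups $F_N$ increase with $N$.

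\begin{lemma}\label{l:dense}
The image of $\bigcup F_N$ is dense in $E/Z$.
\end{lemma}
\begin{proof}
Let $F$ be the closure of this image. Let $g$ be a smooth word and $\tau$ a reflection. Apply Lemma \ref{l:rectify} to $\sigma:=g\tau g^{-1}$, with $b_j=g_j$. Then $u\sigma_1u^{-1}$ belongs to some $F_N$, and $\|\sigma_2\|_Z\leq C\eta^{1/2}$ by Proposition \ref{p:matching}. Letting $\eta\to0$ shows that $\sigma\in F$. Thus $G$ normalizes $F$, and the preimage $G_0$ of $F$ in $G$ is a normal subgroup.

Choose smooth words $a,b$, supported in one cell, whose time-one maps do not commute. Let $\tau$ be a reflection which moves that cell. In $\PP$ the element $\tau a^{-1}\tau^{-1}$ commutes with $a$ and $b$, so $[[a,\tau],b]=[a,b]$. Hence $[a,b]\in G_0$. By (A2), $G_0$ maps onto $\Ham(M)$. The kernel of $G\to\Ham(M)$ is central, so $G_0$ contains $[G,G]=G$. Since $G$ is dense in $E$, the lemma follows.
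\end{proof}

For markings $\iota,\iota'$ set $|\iota,\iota'|:=D_{\iota'\iota^{-1}}(\iota(0))$. By Lemma \ref{l:D} this is a bounded pseudo-distance, invariant under the shift of $k$. On the cell $\iota(Q/N)$ the function $D_{\iota'\iota^{-1}}$ differs from it by at most $C/N$. We call $|\iota,\iota'|$ the \textit{size} of the corresponding reflection.

\begin{lemma}\label{l:lift}
The homomorphism $A_N\to E/Z$ lifts to a homomorphism $s_N:A_N\to E$ with the following properties.

(i) If $\sigma$ is a product of disjoint reflections of size at most $r$, where $r\geq1/N$, then $\|s_N(\sigma)\|\leq C\,r\,m(\sigma)^{1/2}$.

(ii) Each $s_N(w)$ is the image of a word in $[\W,\W]$ which acts as $w$.

(iii) For each $g\in G$ there exist $w_N\in A_N$ such that $s_N(w_N)\to g$.
\end{lemma}
\begin{proof}
For $a\in\PP$ let $\tilde a\in E$ be the image of a word representing it. By Theorem \ref{th:central}, $[\tilde a,\tilde b]$ does not depend on the choices. On the centralizer of $b$, the map $a\mapsto[\tilde a,\tilde b]$ is a homomorphism into $Z$. Therefore:
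\begin{itemize}
\item[$(*)$] if $a$ is a product of commutators of elements which commute with $b$, then $\tilde a$ commutes with $\tilde b$.
\end{itemize}

Let $\tau=(\iota,\iota')_{Q/N}$ be a reflection. For $i=1,2$, let $Y_i$ be the half of $Q/N$ on which $q_i<1/2N$, and let $v_i$ translate it onto the other half. Consider the matchings
\[
\tau_i:=(\iota,\iota')_{Y_i},\qquad\rho_i:=(\iota,\iota t_{v_i})_{Y_i}\,(\iota',\iota't_{v_i})_{Y_i}.
\]
Then $\tau=[\tau_i,\rho_i]$. We define $s_N(\tau):=[\tilde\tau_1,\tilde\rho_1]$.

Since $\tilde\rho_1^{\,2}$ is central, conjugation by $\tilde\rho_1$ inverts $s_N(\tau)$. On the other hand $\tau_2$ and $\rho_2$ commute with $\rho_1$, because $\omega(v_1,v_2)=0$. By $(*)$ this conjugation also fixes $s_N(\tau)$. Hence $s_N(\tau)^2=1$.

Conjugation by a reflection $\tau'$ carries the pair $(\tau_1,\rho_1)$ to the pair associated to $\tau'\tau\tau'$. Thus $s_N(\tau')s_N(\tau)s_N(\tau')=s_N(\tau'\tau\tau')$. These two identities imply the relations of (A5), so $s_N$ extends from the generators to a homomorphism. Every reflection is conjugate to a generator, so the extension has the given value on all reflections. Property (ii) is clear.

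Halving as above shows that any transposition is a commutator of matchings with the same support. By $(*)$, lifts of matchings with disjoint supports commute. In (i) we thus have $s_N(\sigma)=[\tilde a,\tilde b]$, where $a$ and $b$ are the products of the corresponding $\tau_1$ and $\rho_1$. These are matchings supported in the support of $\sigma$, with $D\leq Cr$. Proposition \ref{p:matching} gives
\[
\|s_N(\sigma)\|\leq2\|a\|_Z+2\|b\|_Z\leq C\,r\,m(\sigma)^{1/2}.
\]

Finally, the groups $s_N(A_N)Z$ increase, and their union is dense by Lemma \ref{l:dense}. By (A2), $g$ is a finite product of commutators. Approximate their entries by elements of $s_N(A_N)Z$. The central factors cancel, which proves (iii).
\end{proof}

\begin{prop}\label{p:discrete}
For every $w\in A_N$,
\[
\|s_N(w)\|^2\leq C\bigl(\|D_w\|_{L^1}+N^{-1/2}\bigr).
\]
\end{prop}
\begin{proof}
Set $L(w):=N^{-2n}\sum|\iota,w\iota|$, where the sum has one marking for each cell. Then $L$ is subadditive and $L(w)\leq\|D_w\|_{L^1}+C/N$. We will repeatedly use the fact that a permutation is a product of two involutions preserving each of its cycles.

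We first reduce the number of cycles of $w$ on the set of cells, counting fixed cells as cycles. Divide the cells into at most $CN^n$ groups of diameter at most $CN^{-1/2}$. By Lemma \ref{l:D} (ii) we can choose one marking for each cell so that $|\iota,\iota'|\leq CN^{-1/2}$ within each group. If two cells of a group lie in different cycles, composing with the reflection of their chosen markings merges the cycles. Repeating this we find $\pi\in A_N$, permuting the chosen markings within the groups, such that $w':=\pi w$ has at most $CN^n$ cycles. By Lemma \ref{l:lift} (i), $\|s_N(\pi)\|\leq CN^{-1/2}$. Furthermore
\[
L:=L(w')\leq L(w)+CN^{-1/2}.
\]

Consider a cycle of $w'$, of length $k$. Choose a marking $\kappa_0$ in it, and for $0\leq i<k$ set
\[
\kappa_i:=(w')^i\kappa_0,\qquad\lambda_i:=\sum_{l<i}|\kappa_l,\kappa_{l+1}|.
\]
Let $r_j:=2^j/N$ for $0\leq j\leq j_0$, where $1\leq r_{j_0}<2$. A \textit{$j$-block} is a maximal interval of indices on which the integer part of $\lambda_i/r_j$ is constant. Let $X_j$ be the set of the first cells of all $j$-blocks, in all cycles, and let $X_{-1}$ be the set of all cells. These sets decrease. For $j\geq0$ their measures satisfy
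\begin{equation}\label{eq:count}
|X_j|\leq CN^{-n}+L/r_j.
\end{equation}

Let $w^{(j)}$ be the first return map of $w'$ to the markings of $X_j$, extended by the identity. It has the same total shift as $w'$, namely zero, so it belongs to $A_N$. We have $w^{(j-1)}=w^{(j)}b_j$, where $b_j$ permutes cyclically those $\kappa_i$ in each $j$-block whose cells lie in $X_{j-1}$. Two markings in a $j$-block are at distance at most $r_j$. Lemma \ref{l:lift} (i) thus gives
\[
\|s_N(b_j)\|\leq Cr_j|X_{j-1}|^{1/2}.
\]

The last element $w^{(j_0)}$ is a product of six involutions, each made of disjoint reflections within $X_{j_0}$. Indeed, it is the product of a permutation and of a shift $f$ with zero sum. If $\zeta$ is a cycle through all of $X_{j_0}$ then $f=(f\zeta)\zeta^{-1}$, and $f\zeta$ cyclically permutes one suitably chosen marking of each cell. Since sizes are bounded, $\|s_N(w^{(j_0)})\|\leq C|X_{j_0}|^{1/2}$.

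Summing, and using Inequality \ref{eq:count},
\[
\|s_N(w')\|\leq\frac CN+C\sum_{j=0}^{j_0}\bigl(r_jN^{-n/2}+(r_jL)^{1/2}\bigr)\leq\frac CN+CL^{1/2}.
\]
The proposition follows.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{th:horizontal}
Let $M$ be a closed simply connected symplectic manifold of dimension at least four. Every $g$ in the universal cover of $\Ham(M)$ satisfies
\[
c\int_MD_g^2\,d\mu\ \leq\ \|g\|\ \leq\ C\Bigl(\int_MD_g\,d\mu\Bigr)^{1/2}.
\]
\end{theorem}
\begin{proof}
The first inequality is Lemma \ref{l:D} (iii). Set $\Phi(g):=\|D_g\|_{L^1}$. By the same lemma,
\[
|\Phi(g')-\Phi(g)|\leq\Phi(g'g^{-1})\leq C\|g'g^{-1}\|^{1/2},
\]
so $\Phi$ extends continuously to $E$.

Given $w\in A_N$, let $u$ be the word provided by Lemma \ref{l:lift} (ii). Its smoothings $u_j$ are products of commutators, so they are normalized. The functions $D_{u_j}$ are uniformly bounded and converge almost everywhere to $D_w$. Hence $\Phi(s_N(w))=\|D_w\|_{L^1}$, and Proposition \ref{p:discrete} reads
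\[
\|s_N(w)\|^2\leq C\bigl(\Phi(s_N(w))+N^{-1/2}\bigr).
\]
We conclude by passing to the limit along the sequence of Lemma \ref{l:lift} (iii).
\end{proof}

\begin{theorem}[Shnirelman's inequality on $\Ham(M)$]\label{th:main}
Let $(M,\omega)$ be any closed connected symplectic manifold of positive dimension. The following are equivalent.

(i) Inequality \ref{eq:shn} holds on $\Ham(M)$ for some $C,\alpha>0$.

(ii) The geodesic distance and the $L^2$ distance between maps define the same topology on $\Ham(M)$.

(iii) $M$ is simply connected and $[\omega]$ is not a real multiple of an integral class.

In this case every $\phi\in\Ham(M)$ satisfies
\begin{equation}\label{eq:final}
\int_M\dist(x,\phi(x))^2\,d\mu\ \leq\ \|\phi\|^2\ \leq\ C\int_M\dist(x,\phi(x))\,d\mu.
\end{equation}
Inequality \ref{eq:shn} then holds for $\alpha=1/2$ and fails for every $\alpha>1/2$.
\end{theorem}
\begin{proof}
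Both distances are right-invariant. By Inequality \ref{eq:mink} the first half of \ref{eq:final} always holds, so (i) implies (ii). Proposition \ref{p:fail} shows that (ii) implies (iii).

Assume (iii). Then $\Gamma$ is dense, so $M$ is not the two-sphere and $n\geq2$. By Lemma \ref{l:D} (ii), $D_g(x)=\dist(x,\phi(x))$ for any lift $g$ of $\phi$. Theorem \ref{th:horizontal} gives the second half of \ref{eq:final}, and H\"older's inequality gives (i) with $\alpha=1/2$. Larger exponents are excluded by Proposition \ref{p:sharp}.
\end{proof}

\subsection{Discussion}

The two differences from the volume-preserving theory have separate origins. The arithmetic condition comes from Lemma \ref{l:green}: each particle keeps track of its action modulo $\Gamma$, and this information disappears exactly when $\Gamma$ is dense. The exponent comes from Equation \ref{eq:linear}: a Hamiltonian motion can imitate a small incompressible displacement, but by Inequality \ref{eq:flux} it produces the non-Hamiltonian part only at second order.

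Proposition \ref{p:sharp} also shows that the exponent on the right hand side of Theorem \ref{th:horizontal} is optimal when $\Gamma$ is cyclic. In neither case do our estimates determine the geodesic distance up to bounded factors. Such a description would have to include the integrals appearing in Inequality \ref{eq:flux}.

\appendix

\section{Review of the quoted results}\label{s:appendix}

\noindent\textbf{(A1) Completions}, cf. \cite{bk} Section 1.1. Let $d$ be a right-invariant metric inducing the topology of a topological group. The completion with respect to $d(x,y)+d(x^{-1},y^{-1})$ is a topological group, in which the original group is dense. We apply this to $G$ modulo the normal subgroup $\{\|g\|=0\}$. The norm extends continuously, and its balls form a basis of neighbourhoods of the identity.

\medskip
\noindent\textbf{(A2) Banyaga's theorems} \cite{banyaga}. If an open set $U$ is a union of open sets $U_i$, then $G(U)$ is generated by the groups $G(U_i)$; this is \textit{fragmentation}. If $M$ is closed and connected, then $\Ham(M)$ is simple and its universal cover is perfect.

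\medskip
\noindent\textbf{(A3) Routing} \cite{acg}. Every permutation of the grid $\{1,\dots,k\}^d$ is a product of at most $(2d-1)k$ permutations, each consisting of disjoint exchanges of adjacent vertices.

\medskip
\noindent\textbf{(A4) The symplectic group}, cf. \cite{artin} Chapter V. Every proper normal subgroup of $Sp(2n,\R)$ is contained in $\{\pm Id\}$.

\medskip
\noindent\textbf{(A5) The affine symmetric group}, cf. \cite{bb} Section 8.3. For $k\geq3$, the group $\{f\in\Z^k:\sum f_i=0\}\rtimes S_k$ is generated by $k$ reflections $\tau^{(i)}$, $i\in\Z/k$. Defining relations are $(\tau^{(i)})^2=1$, $\tau^{(i)}\tau^{(j)}\tau^{(i)}=\tau^{(j)}\tau^{(i)}\tau^{(j)}$ for $j=i\pm1$, and $\tau^{(i)}\tau^{(j)}=\tau^{(j)}\tau^{(i)}$ otherwise. Every reflection is conjugate to a generator.

\end{document}
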